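\documentclass[a4paper,DIV=12,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\VConv}{VConv}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Id}{Id}

\setkomafont{title}{\normalfont\Large}
\title{Singular valuations and Weil's localization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Weil asked whether every continuous translation invariant valuation on convex bodies in $\R^d$ is the total mass of a curvature measure. We show that this is true for $d\le 3$ and false for $d\ge 4$: it fails precisely in the degrees $2\le k\le d-2$. The counterexamples come from valuations on convex functions with an isolated singularity which, unlike that of a functional intrinsic volume, cannot be removed by changing the integral representation. The same construction yields monotone valuations that are not integrals of mixed volumes. We also prove that every continuous, dually epi-translation invariant valuation of positive degree is given on smooth convex functions by a principal value integral.
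\end{abstract}

\section{Introduction}

A real-valued functional $\varphi$ on the space $\K(\R^d)$ of convex bodies in $\R^d$ is a valuation if
\[
\varphi(K\cup L)+\varphi(K\cap L)=\varphi(K)+\varphi(L)
\]
whenever $K\cup L$ is convex. On the space $\Conv(\R^n,\R)$ of finite convex functions, equipped with locally uniform convergence, one uses the pointwise maximum and minimum instead. We write $\Val_k(\R^d)$ for the continuous, translation invariant, $k$-homogeneous valuations on $\K(\R^d)$. Similarly, $\VConv_k(\R^n)$ consists of the continuous $k$-homogeneous valuations on $\Conv(\R^n,\R)$ that are \emph{dually epi-translation invariant}, that is, unchanged by the addition of affine functions. Support functions link the two settings, with $d=n+1$.

McMullen \cite{McMullen80} proved that the elements of $\Val_{d-1}(\R^d)$ are the integrals of continuous functions against the surface area measure. In the intermediate degrees, Alesker's solution of McMullen's conjecture \cite{Alesker} provides dense subspaces, but no such representation. Under symmetry assumptions one encounters singular integrals. The basic example is the Hadwiger theorem on convex functions of Colesanti, Ludwig and Mussnig, which we state in the form given by Knoerr.

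\begin{theorem}[\cite{CLM1,KnoerrSingular}]\label{thm:Hadwiger}
Let $1\le k\le n-1$. The $\SO(n)$-invariant elements of $\VConv_k(\R^n)$ are precisely the functional intrinsic volumes
\[
f\mapsto\lim_{\epsilon\to0}\int_{\{|x|>\epsilon\}}\zeta(|x|)\,d\Phi_k(f,x).
\]
Here $\Phi_k$ is the $k$th Hessian measure, and $\zeta\in C((0,\infty))$ has bounded support and is such that $t^{n-k}\zeta(t)\to0$ and $\int_t^\infty\zeta(s)s^{n-k-1}ds$ converges for $t\to0$.
\end{theorem}

Knoerr \cite{KnoerrSingular} also determined the $\zeta$ for which this integral converges absolutely for all $f$. When it does not, the fault lies with the choice of the measure: by \cite{CLM3}, every functional intrinsic volume is the integral of a continuous, compactly supported function against a mixed Monge--Amp\`ere measure. The same happens for zonal valuations on convex bodies \cite{KnoerrZonal,BHO}. This suggests that every continuous valuation might be the total mass of some locally defined measure.

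The precise question is due to Weil. Following \cite{SchuhmacherWannerer}, a \emph{curvature measure} is a weakly continuous map $\Phi$ from $\K(\R^d)$ to the finite signed Borel measures on $\R^d$ such that $\Phi(K+x,\beta+x)=\Phi(K,\beta)$, and such that $\Phi(K)=\Phi(L)$ on every open set $O$ with $K\cap O=L\cap O$. Weil \cite{Weil1,Weil2} called $\Phi$ a \emph{local extension} of its total mass $K\mapsto\Phi(K,\R^d)$, and he built a translative integral geometry on this notion. He proved that curvature measures are automatically valuations, and that on polytopes every weakly continuous, translation invariant valuation has a local extension. Whether every continuous, translation invariant valuation on $\K(\R^d)$ has one was left open in \cite{Weil2}.

One can also localize with respect to the normal direction. An \emph{area measure} \cite{KnoerrArea} is a weakly continuous, translation invariant valuation $\Psi$ with values in the finite signed measures on $S^{d-1}$ such that $\Psi(K)=\Psi(L)$ on every open set on which the support functions $h_K$ and $h_L$ agree. Our main result settles both versions of the problem.

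\begin{theorem}\label{thm:Weil}
Let $1\le k\le d-1$. The following are equivalent:
\begin{enumerate}
\item Every element of $\Val_k(\R^d)$ is the total mass of a curvature measure.
\item Every element of $\Val_k(\R^d)$ is the total mass of an area measure.
\item $k=1$ or $k=d-1$.
\end{enumerate}
\end{theorem}

The valuations of degree $0$ and $d$ are the multiples of the Euler characteristic and the volume, which have local extensions. Thus the answer to Weil's question is positive for $d\le3$ and negative for $d\ge4$. In particular, McMullen's theorem has no analogue for $2\le k\le d-2$, even if the area measure is allowed to depend on the valuation.

The counterexamples are constructed on convex functions. Let $\M_k$ be the space of polynomials on symmetric $(n\times n)$-matrices spanned by the $k$-minors. We call a measurable map $P:\R^n\to\M_k$ a \emph{density} of $\mu\in\VConv_k(\R^n)$ if
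\[
\mu(f)=\int_{\R^n}P_x(D^2f(x))\,dx
\]
for all smooth convex functions $f$, with an absolutely convergent integral. A valuation with a density in $C_c^\infty(\R^n,\M_k)$ is called \emph{smooth}. By a \emph{local functional} (compare \cite{KnoerrLocal}) we mean a weak* continuous, dually epi-translation invariant valuation $\Psi$ with values in the finite signed measures on $\R^n$ such that $\Psi(f)=\Psi(h)$ on every open set on which $f=h$.

\begin{theorem}\label{thm:singular}
Let $2\le k\le n-1$. There exists $\mu\in\VConv_k(\R^n)$ with the following properties:
\begin{enumerate}
\item $\mu$ has an integrable, compactly supported density $P$ that is smooth on $\R^n\setminus\{0\}$. For a sequence $\epsilon_l\to0$, the truncations $1_{\{|x|>\epsilon_l\}}P$ define smooth valuations that converge to $\mu$ uniformly on compact subsets of $\Conv(\R^n,\R)$.
\item For every density $P'$ of $\mu$ there is a convex function $f$, smooth on $\R^n\setminus\{0\}$, with $\int_{\{|x|<1\}}|P'_x(D^2f(x))|\,dx=\infty$.
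\item $\mu$ is not the total mass of a local functional.
\end{enumerate}
\end{theorem}

Like a functional intrinsic volume, $\mu$ is thus a principal value integral with an isolated singularity, but now the principal value cannot be avoided.

The construction also has a consequence for monotone valuations. By results of Firey \cite{Firey} and McMullen \cite{McMullen90}, the monotone elements of $\Val_1(\R^d)$ and $\Val_{d-1}(\R^d)$ are mixed volumes. Integrals of mixed volumes, which were studied by Dang and Xiao \cite{DangXiao}, are the natural candidates in the remaining degrees. They do not suffice, even with signs.

\begin{theorem}\label{thm:monotone}
Let $2\le k\le d-2$. There is a monotone valuation in $\Val_{d-k}(\R^d)$ that is not of the form
\begin{equation}\label{eq:mixed}
K\mapsto\int V(K[d-k],L_1,\dots,L_k)\,d\pi(L_1,\dots,L_k)
\end{equation}
for a finite signed Borel measure $\pi$ on the $k$-tuples of convex bodies in the unit ball.
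\end{theorem}

Finally, we show that principal values do suffice on smooth functions, without any symmetry. The balls in Theorem \ref{thm:Hadwiger} are replaced by the sets on which the coefficients are large.

\begin{theorem}\label{thm:PV}
Let $1\le k\le n$. For every $\mu\in\VConv_k(\R^n)$ there is a measurable, compactly supported map $P:\R^n\to\M_k$ with $\vol\{|P|>s\}=o(1/s)$ for $s\to\infty$ such that
\[
\mu(f)=\lim_{s\to\infty}\int_{\{|P|\le s\}}P_x(D^2f(x))\,dx\quad\text{for all }f\in\Conv(\R^n,\R)\cap C^\infty(\R^n).
\]
\end{theorem}

We do not know whether $P$ can always be chosen to be integrable.

Let us describe the idea behind the counterexamples. We regard one coordinate $t$ as time. A convex function $f(t,z)$ then defines a motion of particles, where the particle with label $p$ is located at the point $z$ with $\nabla_zf(t,z)=p$. Our valuations measure the work done on these particles by a sum of $J$ shear fields, which have rapidly increasing frequencies and act during nested sets of times. Convexity bounds the kinetic energy, and this gives an estimate of order $\sqrt J$. For the total variation of a local extension, this order cannot be improved.

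The valuation itself is much smaller. A shear field does little work unless the map from labels to positions is far from affine at the corresponding scale, and a martingale argument shows that this happens on few scales only. Because the sets of times are nested, all $J$ scales are tested on the same map. Nested thin strips play a similar role in the construction of functions that are not Jacobians by Burago and Kleiner \cite{BuragoKleiner}.

\subsection{Plan of this article}
Section \ref{sec:prelim} collects background material and shows how to pass from curvature measures to area measures. The main inequality is proved in Section \ref{sec:inequality}. Section \ref{sec:singular} contains the lower bound for local extensions and the proof of Theorem \ref{thm:singular}. In Section \ref{sec:bodies} we turn to convex bodies and prove Theorems \ref{thm:Weil} and \ref{thm:monotone}. The proof of Theorem \ref{thm:PV} in Section \ref{sec:PV} depends only on Section \ref{sec:prelim}.

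\section{Preliminaries}\label{sec:prelim}

We write $B_r$ for the closed ball of radius $r$ about the origin, $|A|$ for the operator norm of a matrix, and $|A|_H:=|H^{-1/2}AH^{-1/2}|$ if $H$ is positive definite. The norm of a measure is its total variation. The letters $C,c$ denote positive constants that depend only on the dimension and on cut-off functions that are fixed once and for all.

\subsection{Valuations on convex functions}
By \cite{CLMhom}, every continuous, dually epi-translation invariant valuation is a sum of homogeneous ones of degree $0,\dots,n$. Moreover, the polarization
\begin{equation}\label{eq:polarization}
\bar\mu(f_1,\dots,f_k)=\frac1{k!}\sum_{S\subset\{1,\dots,k\}}(-1)^{k-|S|}\mu\Big(\sum_{i\in S}f_i\Big)
\end{equation}
of $\mu\in\VConv_k(\R^n)$ is additive and positively homogeneous in each argument, and $\bar\mu(f,\dots,f)=\mu(f)$. We extend it multilinearly to differences of convex functions, and in particular to $C_c^\infty(\R^n)$.

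By \cite{KnoerrSupport}, there is a compact set $\supp\mu$ such that $\mu(f)=\mu(h)$ whenever $f=h$ on a neighborhood of it. We use the norm
\[
\|\mu\|:=\sup\{|\mu(f)|:f\text{ convex and $1$-Lipschitz}\}.
\]
On a given ball, the members of a compact subset of $\Conv(\R^n,\R)$ agree with convex functions that have a common global Lipschitz constant. Hence a series of valuations with summable norms and supports in a common ball converges uniformly on compact subsets.

Every $P\in C_c^\infty(\R^n,\M_k)$ is the density of an element of $\VConv_k(\R^n)$, which is obtained by integrating a differential form over the differential cycle \cite{KnoerrSmooth}. The following result is only needed for Theorem \ref{thm:PV}.

\begin{theorem}[\cite{KnoerrPWS}]\label{thm:PWS}
For $\mu\in\VConv_k(\R^n)$ and $\vartheta\in C_c^\infty(\R^n)$, the valuation $(\vartheta*\mu)(f):=\int\vartheta(x)\mu(f(\cdot+x))\,dx$ is smooth.
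\end{theorem}

\subsection{Valuations on convex bodies}\label{sec:prelimBodies}
Our reference for convex bodies is \cite{Schneider}. The homogeneous decomposition and the polarization are available here as well \cite{McMullen77}, and we extend polarizations, mixed volumes and mixed area measures multilinearly to differences of support functions. The space $\Val_k(\R^d)$ is complete with respect to $\|\varphi\|:=\sup_{K\subset B_1}|\varphi(K)|$.

Let $d=n+1$. We identify $\R^n$ with the open lower hemisphere by sending $x$ to the direction of $(x,-1)$. Every $\mu\in\VConv_k(\R^n)$ induces
\begin{equation}\label{eq:phimu}
\varphi_\mu\in\Val_k(\R^d),\qquad \varphi_\mu(K):=\mu(h_K(\cdot,-1)),\qquad\|\varphi_\mu\|\le\|\mu\|.
\end{equation}
Conversely, a convex function $f$ agrees on $B_4$ with $h_{K_f}(\cdot,-1)$, where $K_f$ is the convex hull of the points $(p,\langle p,x\rangle-f(x))$ with $x\in B_4$ and $p\in\partial f(x)$. For $g\in C_c^\infty(\R^n)$, let $\tilde g$ be the $1$-homogeneous function that satisfies $\tilde g(\cdot,-1)=g$ and vanishes on the upper half-space. It is smooth on the sphere and therefore a difference of support functions.

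The $k$-homogeneous component of an area measure $\Psi$ is a fixed linear combination of the measures $\Psi(sK)$, $s=0,\dots,d$. It is thus again an area measure, and its total mass is the $k$-homogeneous component of the total mass of $\Psi$. The same applies to local functionals.

\begin{lemma}\label{lem:curvArea}
Let $1\le k\le d-1$. If $\varphi\in\Val_k(\R^d)$ is the total mass of a curvature measure, then it is the total mass of an area measure.
\end{lemma}
\begin{proof}
Let $\Phi$ be the curvature measure. It is a valuation \cite{Weil2}, and by the homogeneous decomposition of Kiderlen and Weil \cite{KiderlenWeil} we may assume that $\Phi(sK,s\beta)=s^k\Phi(K,\beta)$. Locality and translation invariance imply that $\Phi(K)$ vanishes outside $K$ and equals a fixed multiple of the Lebesgue measure in the interior of $K$. This multiple is zero since $k<d$, so $\Phi(K)$ is concentrated on $\partial K$.

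Let $p_K$ be the metric projection onto $K$, and let $\Psi(K)$ be the image of $\Phi(K+B_1)$ under $x\mapsto x-p_K(x)$. This is a measure on $S^{d-1}$, and $\Psi$ is translation invariant. If $K_i\to K$, then $p_{K_i}\to p_K$ locally uniformly and the measures $\Phi(K_i+B_1)$ are bounded, so $\Psi$ is weakly continuous. If $h_K=h_L$ on an open set $O\subset S^{d-1}$, then $K+B_1$ and $L+B_1$ have the same boundary points with a given normal in $O$, and the two bodies coincide near each of these points. Hence $\Psi(K)=\Psi(L)$ on $O$.

Let $K\cup L$ be convex. On the set of points that are equidistant from $K$ and $L$, the metric projections onto $K$, $L$, $K\cup L$ and $K\cap L$ agree, and we apply the valuation property of $\Phi$. On the open set of points closer to $K$, the parallel bodies and metric projections of $K$ and $K\cup L$ agree, as do those of $L$ and $K\cap L$, and we apply locality. The remaining set is symmetric to this one, so $\Psi$ is a valuation. Its total mass is $\varphi(K+B_1)$, whose $k$-homogeneous component is $\varphi$.
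\end{proof}

\section{An inequality for oscillating densities}\label{sec:inequality}

In this section $k\ge2$, and we write points of $\R^{k+1}$ as $(t,z)\in\R\times\R^k$. A dot denotes the derivative in $t$, and $v_R$ denotes the mean of a function $v$ over a cube $R\subset\R^k$. For $m\in C_c^\infty(\R^{k+1},\R^k)$ and smooth $f$ set
\begin{equation}\label{eq:nu}
\nu_m(f):=-\int_{\R^{k+1}}\big\langle m,\cof(D_z^2f)\,\nabla_z\dot f\big\rangle\,dt\,dz .
\end{equation}
By Cramer's rule, the components of $\cof(D_z^2f)\nabla_z\dot f$ are $k$-minors of $D^2f$ up to sign. Thus \eqref{eq:nu} defines a smooth valuation $\nu_m\in\VConv_k(\R^{k+1})$.

\subsection{The partial Legendre transform}
Let $X:=[-2,2]^k$.

\begin{lemma}\label{lem:Legendre}
Let $f=f_0+|z|^2/2$, where $f_0$ is smooth, convex and $1$-Lipschitz. Let $p\mapsto Z(t,p)$ be the inverse of the diffeomorphism $\nabla_zf(t,\cdot)$. Then:
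\begin{enumerate}
\item $D_pZ$ is symmetric, $0\le D_pZ\le\Id$, and $|Z(t,p)-Z(s,p)|\le2|t-s|^{1/2}$.
\item $\int_0^1\int_X|\dot Z|^2\,dp\,dt\le C$.
\item $\int_0^1|\ddot Z_R|\,dt\le C/\sigma$ for every cube $R$ of side length $\sigma$.
\item If $\supp m\subset[0,1]\times B_1$, then $\nu_m(f)=\int_0^1\int_X\langle m(t,Z),\dot Z\rangle\,dp\,dt$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $Z=\nabla_pu$ for the smooth function $u(t,p):=\sup_z(\langle p,z\rangle-f(t,z))$. Moreover,
\[
D_pZ=(D_z^2f)^{-1},\qquad\dot u=-\dot f,\qquad\dot Z=-(D_z^2f)^{-1}\nabla_z\dot f,
\]
where the right hand sides are evaluated at $(t,Z)$. Hence $0\le D_pZ\le\Id$ and $|\dot u|\le1$. Since $-u(\cdot,p)$ is a partial infimum of a convex function, $\ddot u\le0$.

The function $w=u(t,\cdot)-u(s,\cdot)$ satisfies $|w|\le|t-s|$ and $|D^2w|\le1$. Taylor's formula gives $|\nabla w|\le2|t-s|^{1/2}$, which proves 1. For 2, note that
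\[
|\dot Z|^2\le|\nabla_p\dot u|^2-\ddot u\,\Delta_pu=\tfrac12\Delta_p(\dot u^2)-\partial_t(\dot u\,\Delta_pu).
\]
We multiply by a non-negative cut-off function equal to $1$ on $[0,1]\times X$, integrate by parts, and use that $\dot u$ and $\Delta_pu$ are bounded. Next, $|\ddot Z_R|\le\sigma^{-k}\int_{\partial R}|\ddot u|$ by the divergence theorem, and $\int_0^1|\ddot u|\,dt\le2$. This shows 3. Finally, 4 follows from the substitution $p=\nabla_zf(t,z)$ and the bound $|Z-p|\le1$.
\end{proof}

\subsection{Three auxiliary estimates}
For $\kappa\ge1$, $\delta>0$, a unit vector $\theta$ and a positive semi-definite $(k\times k)$-matrix $Q$ set
\[
\gamma(Q,\theta):=\frac{\tr Q}{\tr Q+\delta+\kappa|Q\theta|}\in[0,1].
\]
Comparing numerators and denominators, we see that
\begin{equation}\label{eq:gammaLip}
|\gamma(Q',\theta)-\gamma(Q,\theta)|\le C\kappa\,\frac{|Q'-Q|}{\tr Q+\delta}.
\end{equation}

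\begin{lemma}\label{lem:directions}
For every $\epsilon\in(0,1)$ there are $\kappa\ge1$ and unit vectors $\theta_1,\dots,\theta_{j_0}$ such that $\sum_{j=1}^{j_0}\gamma(Q,\theta_j)\le\epsilon j_0$ for all $\delta>0$ and $Q\ge0$.
\end{lemma}
\begin{proof}
Take $j_0\ge2k/\epsilon$ unit vectors, any $k$ of which are linearly independent. By compactness there is $\alpha\in(0,1)$ such that every unit vector $e$ satisfies $|\langle e,\theta_j\rangle|\ge\alpha$ for all but at most $k-1$ indices $j$. If $e$ is an eigenvector for the largest eigenvalue of $Q$, then $|Q\theta|\ge\frac1k\tr Q\,|\langle e,\theta\rangle|$. Thus $\gamma(Q,\theta_j)\le k/(\kappa\alpha)$ for all but at most $k-1$ indices, and we may take $\kappa=2k/(\alpha\epsilon)$.
\end{proof}

\begin{lemma}\label{lem:Poincare}
For every $\alpha>0$ there is $M(\alpha)\ge1$ with the following property. Let a cube $R$ of side length $\sigma$ be divided into congruent cubes of side length at most $\sigma/M(\alpha)$. Let $v:R\to\R^k$ be $1$-Lipschitz, and let $A$ be the function that equals the mean of $Dv$ on each of the small cubes. Then
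\[
|v-v_R|_R\le\sigma\,(C|A|_R+\alpha),
\]
where $C$ does not depend on $\alpha$.
\end{lemma}
\begin{proof}
We may assume that $R=[0,1]^k$ and $v_R=0$. Let $C$ be the constant in the $L^1$-Poincar\'e inequality on $R$. If the claim fails for some $\alpha$, there are counterexamples $v_i$ for subdivisions whose mesh tends to $0$. Along a subsequence, $v_i\to v$ uniformly and $A_i\to Dv$ weakly in $L^1$. Then $\int_R|v|\ge C\int_R|Dv|+\alpha$, which is impossible.
\end{proof}

\begin{lemma}\label{lem:paths}
Let $b\in C^1(\R^k,\R^k)$ satisfy $|b|\le1$ and $|Db|\le N$. Let $I$ be a compact interval, let $a\in C^1(I,[0,1])$ vanish at its endpoints, and let $x,y\in C^1(I,\R^k)$. Then
\[
\Big|\int_Ia\,\big(\langle b(x),\dot x\rangle-\langle b(y),\dot y\rangle\big)\,dt\Big|\le\frac CN\int_I|\dot a|\,dt+C\int_I\min(1,N|x-y|)\,(|\dot x|+|\dot y|)\,dt .
\]
\end{lemma}
\begin{proof}
Fix $\Pi\in C_c^\infty(\R^k,\R^k)$ with $\Pi(w)=w$ for $|w|\le1$. Put $w:=N(x-y)$ and $G:=N^{-1}\langle b(y),\Pi(w)\rangle$. Then $\langle b(x),\dot x\rangle-\langle b(y),\dot y\rangle-\dot G$ equals
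\[
\langle b(x)-b(y),\dot x\rangle+\big\langle b(y),(\Id-D\Pi(w))(\dot x-\dot y)\big\rangle-N^{-1}\langle Db(y)\dot y,\Pi(w)\rangle .
\]
Each term is bounded by $C\min(1,|w|)(|\dot x|+|\dot y|)$. It remains to note that $\int a\dot G=-\int\dot aG$ and $|G|\le C/N$.
\end{proof}

\subsection{Construction of the density}\label{sec:construction}
Fix non-zero smooth functions $a$ on $\R$ and $\chi$ on $\R^k$ with values in $[0,1]$, supported in $(0,1)$ and $B_1$ respectively. Given $\epsilon\in(0,1)$, take $\kappa$ and $\theta_1,\dots,\theta_{j_0}$ from Lemma \ref{lem:directions}. We extend the sequence $(\theta_j)$ periodically and choose unit vectors $\eta_j\perp\theta_j$.

Let $J\ge2$ be an integer and $\delta:=J^{-2}$. We construct sets $[0,1]=E_0\supset E_1\supset\dots\supset E_J$, each a finite union of disjoint closed intervals of equal length. Put $\lambda_0=N_0=1$, and for $j=1,\dots,J$ make the following choices in order.
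\begin{enumerate}
\item Choose a power $S_j$ of $1/2$ with
\begin{equation}\label{eq:S}
S_j\le1/J,\qquad 4k\,M(\delta/J)\,N_{j-1}S_j\le1.
\end{equation}
\item Divide all components of $E_{j-1}$ into intervals of a common length $\tau_j$ with
\begin{equation}\label{eq:tau}
N_{j-1}\sqrt{\tau_j}\le1/J.
\end{equation}
\item Let $E_j$ be the union of the middle subintervals of length $r_j<\tau_j$ of these intervals, and put
\[
\lambda_j:=\frac1{\vol(E_j)},\qquad\ell_j:=r_j\sqrt{\lambda_j},\qquad N_j:=\frac J{\ell_j}.
\]
The product $\lambda_jr_j$ does not depend on $r_j$, so $\lambda_j\to\infty$ and $\ell_j\to0$ for $r_j\to0$. Choose $r_j$ so small that
\begin{equation}\label{eq:r}
\lambda_j\ge J^2\lambda_{j-1},\qquad\ell_j\le\tau_j/J,\qquad\kappa J\ell_j\le S_j,\qquad\sqrt{r_j}\le\delta S_j/J.
\end{equation}
\end{enumerate}
Finally, choose $S_{J+1}$ according to \eqref{eq:S} and set $E_{J+1}:=\emptyset$. Note that $N_j\ge J$ for $j\ge1$.

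Let $a_j$ be the function that equals $a((t-s)/r_j)$ on each component $[s,s+r_j]$ of $E_j$ and vanishes elsewhere. We define
\[
b_j(z):=\chi(z)\cos(N_j\langle\theta_j,z\rangle)\,\eta_j,\qquad m_j(t,z):=\sqrt{\lambda_j}\,a_j(t)b_j(z),\qquad m:=\sum_{j=1}^Jm_j .
\]

\begin{proposition}\label{prop:upper}
If $J$ is sufficiently large in terms of $\epsilon$, then $\|\nu_m\|\le C\sqrt{\epsilon J}$.
\end{proposition}

\subsection{Proof of the inequality}
If $f_0$ is convex and $1$-Lipschitz, then $\nu_m(f_0)$ is the coefficient of $s^k$ in the polynomial $\nu_m(sf_0+|z|^2/2)$, $s\in[0,1]$, which has degree at most $k$. By approximation it therefore suffices to estimate $\nu_m(f)$ for $f$ as in Lemma \ref{lem:Legendre}. We fix such a function.

For $1\le j\le J+1$, let $Q_j(t,p)$ be the mean of $D_pZ(t,\cdot)$ over the dyadic cube of side length $S_j$ that contains $p\in X$. Then $0\le Q_j\le\Id$. If $t$ belongs to a component $[s,s+r_j]$ of $E_j$, put $\hat Q_j(t,p):=Q_j(s,p)$. The divergence theorem, Lemma \ref{lem:Legendre} and \eqref{eq:r} give
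\begin{equation}\label{eq:freeze}
|\hat Q_j-Q_j|\le C\sqrt{r_j}/S_j\le C\delta/J .
\end{equation}
We assume that $J$ is so large that $\tr\hat Q_j+\delta$ and $\tr Q_j+\delta$ differ at most by a factor of $2$.

For each component $I$ of $E_j$, we divide every dyadic cube of side length $S_j$ in $X$ into dyadic cubes $R$, whose side length $\sigma$ is determined by
\begin{equation}\label{eq:sigma}
\kappa/2<N_j\,\sigma\,(\tr\hat Q_j+\delta)\le\kappa .
\end{equation}
This is possible because \eqref{eq:S} and \eqref{eq:r} imply
\begin{equation}\label{eq:sigmaRange}
M(\delta/J)\,S_{j+1}\le\frac1{4kN_j}\le\sigma\le\kappa J\ell_j\le S_j .
\end{equation}
The matrix $\hat Q_j$ is constant on $I\times R$. On this set we compare $Z$ with
\[
Y_j(t,p):=Z_R(t)+\hat Q_j\,(p-p_R),
\]
where $p_R$ is the center of $R$. Since $\dot Y_j=\dot Z_R$, Jensen's inequality shows that
\begin{equation}\label{eq:Jensen}
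\int_X|\dot Y_j|^2\,dp\le\int_X|\dot Z|^2\,dp\quad\text{for }t\in E_j .
\end{equation}
Consider the functions $w_j:=\min(1,N_j|Z-Y_j|)$ and $\gamma_j:=\gamma(\hat Q_j,\theta_j)$ on $E_j\times X$. Let $\omega_j$ be the mean of $w_j+\gamma_j$ over this set, and put
\[
e_j:=\int_{E_j\setminus E_{j+1}}\int_X|\dot Z|^2\,dp\,dt .
\]

\begin{lemma}\label{lem:single}
$|\nu_{m_j}(f)|\le C/J+C\sqrt{e_j\omega_j}$.
\end{lemma}
\begin{proof}
We use part 4 of Lemma \ref{lem:Legendre}, and we apply Lemma \ref{lem:paths} to the field $b_j/C$ and the curves $Z(\cdot,p)$, $Y_j(\cdot,p)$ on each component of $E_j$. There are $1/(\lambda_jr_j)$ components, and $\sqrt{\lambda_j}/(\lambda_jr_jN_j)=1/J$. Hence
\begin{equation}\label{eq:split}
|\nu_{m_j}(f)|\le\frac CJ+C\sqrt{\lambda_j}\int_{E_j}\int_Xw_j(|\dot Z|+|\dot Y_j|)+\sqrt{\lambda_j}\sum_{I,R}\vol(R)\int_I|(b_j(Y_j))_R|\,|\dot Z_R|\,dt .
\end{equation}

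Consider first the pairs $(I,R)$ with $\tr\hat Q_j<\delta$. For these, \eqref{eq:sigma} gives $\kappa J\ell_j/4<\sigma\le\kappa J\ell_j$, so $\sigma$ takes at most two values. If $I'$ is the interval of length $\tau_j$ from which $I$ was obtained, then
\[
\int_I|\dot Z_R|\,dt\le r_j\int_{I'}\big(|\ddot Z_R|+\tau_j^{-1}|\dot Z_R|\big)\,dt .
\]
For each of the two values of $\sigma$, we sum over all $I$ and all dyadic cubes $R\subset X$ of this size. By parts 2 and 3 of Lemma \ref{lem:Legendre}, these pairs contribute at most $C\ell_j(1/\sigma+1/\tau_j)\le C/J$ to \eqref{eq:split}.

Now let $\tr\hat Q_j\ge\delta$. The function $\chi(Y_j)$ varies on $R$ by at most $C\sigma\le C/J$. The mean over $R$ of a function $\cos(\alpha+\langle\xi,p\rangle)$ has absolute value at most $C/(1+\sigma|\xi|)$. Using \eqref{eq:sigma}, we obtain
\[
|(b_j(Y_j))_R|\le\frac CJ+\frac C{1+N_j\sigma|\hat Q_j\theta_j|}\le\frac CJ+C\gamma_j .
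\]
Since $\sqrt{\lambda_j}\int_{E_j}\int_X|\dot Y_j|\le C$ by \eqref{eq:Jensen} and the Cauchy--Schwarz inequality, it follows that
\[
|\nu_{m_j}(f)|\le\frac CJ+C\sqrt{\lambda_j}\int_{E_j}\int_X(w_j+\gamma_j)(|\dot Z|+|\dot Y_j|)\,dp\,dt .
\]
We apply the Cauchy--Schwarz inequality again, using $w_j+\gamma_j\le2$ and \eqref{eq:Jensen}. For $j<J$, the times in $E_{j+1}$ contribute at most $C\sqrt{\lambda_j/\lambda_{j+1}}\le C/J$. The times in $E_j\setminus E_{j+1}$ contribute at most $C\sqrt{e_j\omega_j}$.
\end{proof}

\begin{lemma}\label{lem:sum}
If $J$ is sufficiently large in terms of $\epsilon$, then $\sum_{j=1}^J\omega_j\le2\epsilon J$.
\end{lemma}
\begin{proof}
Let $\E$ denote the mean over $E_J\times X$. For $j<J$, each of the intervals of length $\tau_{j+1}$ into which $E_j$ was divided carries the same fraction of $E_j$ as of $E_J$. On such an interval, $\gamma_j(\cdot,p)$ is constant, and $w_j(\cdot,p)$ varies by at most $4N_j\sqrt{\tau_{j+1}}\le4/J$ by Lemma \ref{lem:Legendre} and \eqref{eq:tau}. Therefore
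\begin{equation}\label{eq:transfer}
\omega_j\le\E w_j+\E\gamma_j+4/J\quad\text{for }1\le j\le J .
\end{equation}

We estimate both means in terms of $\beta_j:=|Q_{j+1}-Q_j|/(\tr Q_j+\delta)$. We claim that
\begin{equation}\label{eq:martingale}
\sum_{j=1}^J\E\beta_j\le C\sqrt{J\log J}.
\end{equation}
This is the usual entropy bound for a positive martingale. For a unit vector $e$, let $V_j:=\langle Q_je,e\rangle+\delta\in[\delta,2]$ and $W_j:=V_{j+1}/V_j$. Since $V_j$ is the mean of $V_{j+1}$ over the cubes of side length $S_j$, we have $\E W_j=1$. Thus
\[
(\E|W_j-1|)^2\le\E(\sqrt{W_j}+1)^2\;\E(\sqrt{W_j}-1)^2\le8\,\E(1-\sqrt{W_j})\le-4\,\E\log W_j .
\]
The sum of the right hand sides telescopes and is at most $4\log(2/\delta)$. Hence $\sum_j\E|W_j-1|\le C\sqrt{J\log J}$. As $V_j\le\tr Q_j+\delta$, we obtain \eqref{eq:martingale} by letting $e$ run through finitely many vectors for which the values $\langle Ae,e\rangle$ determine a symmetric matrix $A$.

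On $I\times R$ we apply Lemma \ref{lem:Poincare} for fixed $t$ to the $1$-Lipschitz map $v(p)=Z(t,p)-\hat Q_jp$ and the subdivision into cubes of side length $S_{j+1}$, as we may by \eqref{eq:sigmaRange}. Since $v-v_R=Z-Y_j$, it follows from \eqref{eq:freeze} and \eqref{eq:sigma} that
\[
(w_j)_R\le N_j\sigma\big(C|Q_{j+1}-\hat Q_j|_R+\delta/J\big)\le C\kappa\big((\beta_j)_R+1/J\big).
\]
Thus $\E w_j\le C\kappa(\E\beta_j+1/J)$.

Finally, \eqref{eq:gammaLip} and \eqref{eq:freeze} give $\gamma_j\le\gamma(Q_j,\theta_j)+C\kappa/J$ and $|\gamma(Q_{j+1},\theta)-\gamma(Q_j,\theta)|\le C\kappa\beta_j$ for all $\theta$. We split $\{1,\dots,J\}$ into blocks of $j_0$ consecutive indices and a remainder. In each block we replace all $Q_j$ by the first one and apply Lemma \ref{lem:directions}. This yields, pointwise on $E_J\times X$,
\[
\sum_{j=1}^J\gamma_j\le\epsilon J+j_0+C\kappa+C\kappa j_0\sum_{j=1}^J\beta_j .
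\]
Together with \eqref{eq:transfer} and \eqref{eq:martingale}, we obtain $\sum_j\omega_j\le\epsilon J+C\kappa j_0\sqrt{J\log J}$. The claim follows because $\kappa$ and $j_0$ do not depend on $J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
By Lemma \ref{lem:Legendre}, $\sum_je_j\le C$. The two preceding lemmas therefore give
\[
|\nu_m(f)|\le C+C\Big(\sum_je_j\Big)^{1/2}\Big(\sum_j\omega_j\Big)^{1/2}\le C\sqrt{\epsilon J}
\]
for large $J$, uniformly in $f$.
\end{proof}

\section{Singular valuations without a local extension}\label{sec:singular}

Throughout this section, $2\le k\le n-1$ and $x=(t,z,y)\in\R\times\R^k\times\R^{n-k-1}$. If $n=k+1$, the variable $y$ and all functions of it are to be omitted.

\subsection{Test families}
A \emph{weight} is a matrix field $H(x)=\diag(\rho(t),1,\dots,1)$, where $\rho:\R\to[1,\infty)$ is smooth and $\int_\R(\rho-1)\,dt\le2$. A \emph{test family} with weight $H$ is a finite family of $k$-tuples $g_j=(g_{1j},\dots,g_{kj})$ of smooth functions supported in $B_3$ such that
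\begin{equation}\label{eq:test}
\sum_j\prod_{i=1}^k|D^2g_{ij}(x)|_{H(x)}\le1\quad\text{for all }x\in\R^n.
\end{equation}

\begin{proposition}\label{prop:gap}
For every $\Lambda>0$ there are a smooth valuation $\mu\in\VConv_k(\R^n)$ with density supported in $B_2$ and a test family $(g_j)$ such that
\[
\|\mu\|\le1\qquad\text{and}\qquad\sum_j\bar\mu(g_j)\ge\Lambda .
\]
\end{proposition}
\begin{proof}
We use the notation of Section \ref{sec:construction}. Fix a smooth probability density $\chi_1$ supported in the unit ball of $\R^{n-k-1}$, and set $\mu(f):=\int\nu_m(f(\cdot,\cdot,y))\chi_1(y)\,dy$. This is a smooth valuation with density supported in $B_2$, and $\|\mu\|\le C\sqrt{\epsilon J}$ for large $J$ by Proposition \ref{prop:upper}.

Complete $\theta_j,\eta_j$ to an orthonormal basis $\theta_j,\eta_j,v_{3j},\dots,v_{kj}$ of $\R^k$. With a cut-off function $\zeta$ that is supported in $B_3$ and equals $1$ near $B_2$, define
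\begin{align*}
g_{1j}&:=N_j^{-2}a_j(t)\chi(z)\chi_1(y)\cos(N_j\langle\theta_j,z\rangle),\\
g_{2j}&:=(\lambda_j/J)^{1/2}\,\zeta(x)\,t\,\langle\eta_j,z\rangle,\qquad\qquad g_{ij}:=\tfrac12\zeta(x)\langle v_{ij},z\rangle^2\quad(3\le i\le k).
\end{align*}
Let $\rho:=1+J^{-1}\sum_j\lambda_j\rho_j$, where $\rho_j\ge0$ is smooth, equals $1$ on $E_j$, and has integral at most $2/\lambda_j$. This defines a weight $H$. On $E_j$ we have $N_jr_j\sqrt\rho\ge\sqrt J\ge1$, so $|D^2g_{1j}|_H\le C$. Moreover, $g_{1j}$ is supported in $B_2\cap\{t\in E_j\}$. The left hand side of \eqref{eq:test} is therefore at most
\[
C\sum_{j:\,t\in E_j}\Big(\frac{\lambda_j}{J\rho(t)}\Big)^{1/2}\le2C,
\]
because the terms grow at least by the factor $J$ and the last one is at most $1$. Thus $(g_j)$ becomes a test family after dividing $g_{1j}$ by a constant.

The number $k!\,\bar\mu(g_j)$ is obtained by inserting $f=\sum_is_ig_{ij}$ into the integrand in \eqref{eq:nu} and taking the coefficient of $s_1\cdots s_k$. On $B_2$ and in the basis above,
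\[
D_z^2f=s_1D_z^2g_{1j}+\diag(0,0,s_3,\dots,s_k),\qquad\nabla_z\dot f=s_1\nabla_z\dot g_{1j}+s_2(\lambda_j/J)^{1/2}\eta_j .
\]
The coefficient of $s_1\cdots s_k$ in $-\cof(D_z^2f)\nabla_z\dot f$ is therefore
\[
(\lambda_j/J)^{1/2}\big(\partial_{\theta_j}\partial_{\eta_j}g_{1j}\,\theta_j-\partial_{\theta_j}^2g_{1j}\,\eta_j\big)=(\lambda_j/J)^{1/2}a_j\chi_1\big(b_j+O(1/N_j)\big).
\]
We integrate this against $\chi_1m=\chi_1\sum_im_i$. The term $i=j$ gives $J^{-1/2}(c_0+O(1/J))$, where $c_0=\frac12\int a^2\int\chi^2\int\chi_1^2>0$. A term $i\ne j$ is bounded by
\[
CJ^{-1/2}\sqrt{\lambda_i\lambda_j}\,\vol(E_i\cap E_j)\le CJ^{-1/2}J^{-|i-j|}.
\]
Hence $\sum_j\bar\mu(g_j)\ge c\sqrt J$ for large $J$. After normalizing $\mu$ and the test family, the sum is at least $c/\sqrt\epsilon$, and $\epsilon$ is arbitrary.
\end{proof}

The next lemma shows that all weights are Hessians of uniformly Lipschitz convex functions.

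\begin{lemma}\label{lem:F}
There are constants $C_1,C_2$ such that for every weight $H$ there is a smooth, convex, $C_1$-Lipschitz function $F$ with $F(0)=0$, $D^2F=H$ on $B_4$, and $F(x)=C_1|x|-C_2$ for $|x|\ge7$.
\end{lemma}
\begin{proof}
Let $G$ be the function with $D^2G=H$, $G(0)=0$ and $\nabla G(0)=0$. On $B_8$ we have $0\le G\le C$ and $|\nabla G|\le C$. On this ball, take a regularized maximum of $G$ and $(C+1)(|x|-6)$ that equals the maximum where the two functions differ by at least $1$. It equals $G$ on $B_5$ and the second function for $|x|\ge7$, and we extend it by the latter.
\end{proof}

\subsection{A lower bound for local maps}
Let $\Psi$ be a multilinear map that assigns to $k$-tuples of functions a finite signed measure on an open subset of $\R^n$. We call $\Psi$ \emph{local} if $\Psi(g_1,\dots,g_k)$ vanishes on every open set on which one of the $g_i$ is affine. In this case $\Psi(g_1,\dots,g_k)=\Psi(h_1,\dots,h_k)$ on every open set on which all $g_i-h_i$ are affine. Let $U$ be the interior of $B_4$.

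\begin{lemma}\label{lem:gluing}
Let $\Psi$ be a local multilinear map from $C_c^\infty(U)^k$ to the finite signed measures on $U$, and let $(g_j)$ be a test family with weight $H$. Then there are $h_1,\dots,h_k\in C_c^\infty(U)$ with $|D^2h_i|_H\le1$ and
\[
\sum_j\|\Psi(g_j)\|\le C\,\|\Psi(h_1,\dots,h_k)\|.
\]
\end{lemma}
\begin{proof}
Consider the grid of closed cubes of side length $\alpha>0$ in the coordinates $(\int_0^t\sqrt\rho,\,z,\,y)$. In the original coordinates these are boxes $W$. Let $W^*$ be the box that corresponds to the concentric cube of side length $2\alpha$. We only consider the boxes that meet $B_3$; they cover the supports of all $\Psi(g_j)$. Put
\[
w_{ij}(W):=\alpha+\max_{W^*}|D^2g_{ij}|_H .
\]
If $\alpha$ is small, then $W^*\subset U$, the function $\rho$ varies on $W^*$ at most by a factor of $2$, and $\sum_j\prod_iw_{ij}(W)\le2$ by \eqref{eq:test} and uniform continuity.

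For each $W$, let $j(W)$ be an index that maximizes the quotient $|\Psi(g_j)|(W)/\prod_iw_{ij}(W)$, and let $q_W$ be the maximum. Then
\[
\sum_j|\Psi(g_j)|(W)\le2q_W .
\]
Let $H_W$ be the value of $H$ at a point $x_W\in W$. With respect to the Euclidean structure $H_W$, the sides of $W$ and the margins between $W$ and $\partial W^*$ are comparable to $\alpha$. Hence there is a cut-off function $\zeta_W$, supported in the interior of $W^*$ and equal to $1$ near $W$, whose derivatives of order $r\le2$ are bounded in this structure by $C\alpha^{-r}$. For $j=j(W)$, let $A_{i,W}$ be the first order Taylor polynomial of $g_{ij}$ at $x_W$, and set
\[
h_{i,W}:=\zeta_W\,(g_{ij}-A_{i,W})/w_{ij}(W).
\]
Taylor's formula gives $|D^2h_{i,W}|_H\le C_0$ for a dimensional constant $C_0$.

The boxes fall into $2^n$ classes, in each of which the sets $W^*$ have disjoint interiors. Take the class $\mathcal W$ for which $\sum_{W\in\mathcal W}q_W$ is largest, and put $h_i:=C_0^{-1}\sum_{W\in\mathcal W}h_{i,W}$. Then $|D^2h_i|_H\le1$. By locality, $|\Psi(h_1,\dots,h_k)|(W)=C_0^{-k}q_W$ for $W\in\mathcal W$, and the claim follows.
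\end{proof}

\subsection{Proof of Theorem \ref{thm:singular}}\label{sec:proofSingular}
For $l\ge1$, let $\mu_l$ be the valuation from Proposition \ref{prop:gap} for $\Lambda=2^{(k+2)l}$. Choose a point $x_l$ with $|x_l|=2^{-l}$ and a number $0<s_l\le2^{-l}/100$, and put
\[
(T_lf)(x):=f(x_l+s_lx)/s_l .
\]
The operator $T_l$ preserves convexity and Lipschitz constants, so $\|\mu_l\circ T_l\|\le1$. The density of $\mu_l\circ T_l$ is supported in $U_l:=x_l+s_lU$, and its $L^1$-norm is $s_l^k$ times that of the density of $\mu_l$. We take $s_l$ so small that this norm is at most $1$, and we define
\begin{equation}\label{eq:mu}
\mu:=\sum_{l=1}^\infty2^{-l}\,\mu_l\circ T_l\in\VConv_k(\R^n).
\end{equation}
The balls $U_l$ are separated by the spheres of radii $\epsilon_l:=\frac34\,2^{-l}$. Hence $\mu$ has the first property in Theorem \ref{thm:singular}.

Let $V$ be the open unit ball, and let $\mathcal D$ be the space of differences of convex functions on $\R^n$ that are smooth outside the origin. The following statement involves no continuity assumption.

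\begin{proposition}\label{prop:nonlocal}
There is no local multilinear map $\Psi$ from $\mathcal D^k$ to the finite signed measures on $V$ such that $\Psi(g)$ has total mass $\bar\mu(g)$ for all $g\in C_c^\infty(V)^k$.
\end{proposition}
\begin{proof}
Assume that $\Psi$ exists. For $g\in C_c^\infty(U)^k$, the measure $\Psi(T_l^{-1}g_1,\dots,T_l^{-1}g_k)$ is concentrated on $U_l$ and has total mass $2^{-l}\bar\mu_l(g)$. Transporting it to $U$, we obtain a local multilinear map, to which we apply Lemma \ref{lem:gluing} with the test family belonging to $\mu_l$. If $H_l$ denotes its weight, we find $h_{1l},\dots,h_{kl}\in C_c^\infty(U)$ with
\[
|D^2h_{il}|_{H_l}\le1,\qquad\|\Psi(T_l^{-1}h_{1l},\dots,T_l^{-1}h_{kl})\|\ge c\,2^{(k+1)l}.
\]
Let $F_l$ be the function from Lemma \ref{lem:F} for $H_l$. Then $F_l+h_{il}$ is convex. Put
\[
F:=\sum_l2^{-l}\,T_l^{-1}F_l,\qquad h_i:=\sum_l2^{-l}\,T_l^{-1}h_{il}.
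\]
The function $T_l^{-1}F_l$ is $C_1$-Lipschitz, vanishes at $x_l$, and equals $C_1|x-x_l|-C_2s_l$ for $|x-x_l|\ge7s_l$. Hence the first series converges locally uniformly on $\R^n$, and with all derivatives on compact subsets of $\R^n\setminus\{0\}$. The terms of the second series have disjoint supports, which accumulate only at the origin. Thus $F$ and $F+h_i$ are convex and smooth outside the origin, and so $h_i\in\mathcal D$. By locality,
\[
|\Psi(h_1,\dots,h_k)|(U_l)\ge2^{-kl}\cdot c\,2^{(k+1)l}=c\,2^l\quad\text{for all }l .
\]
This is impossible for a finite measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:singular}]
Suppose that the second property fails for a density $P'$. By polarization, $(g_1,\dots,g_k)\mapsto\bar P'_x(D^2g_1,\dots,D^2g_k)\,dx$ then maps $\mathcal D^k$ to the finite measures on $V$. This contradicts Proposition \ref{prop:nonlocal}.

Suppose that $\mu$ is the total mass of a local functional, which we may assume to be $k$-homogeneous. Its integral against any function in $C_c(\R^n)$ belongs to $\VConv_k(\R^n)$. Hence its polarization \eqref{eq:polarization} extends to a multilinear map on differences of convex functions. This map is local and has total mass $\bar\mu$, so its restriction to $V$ again contradicts Proposition \ref{prop:nonlocal}.
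\end{proof}

\section{Valuations on convex bodies}\label{sec:bodies}

For $h\in C^2(S^{d-1})$, let $D^2h$ denote the Hessian of the $1$-homogeneous extension, restricted to the tangent spaces of the sphere. It vanishes if and only if $h$ is linear, and it is positive semi-definite if and only if $h$ is a support function.

\subsection{Localization in degree one}

\begin{proposition}\label{prop:degreeOne}
Every $\varphi\in\Val_1(\R^d)$, $d\ge2$, is the total mass of a curvature measure and of an area measure.
\end{proposition}
\begin{proof}
Let $A$ be a smooth field of symmetric bilinear forms on $S^{d-1}$. In a local orthonormal frame $(e_a)$, consider the translation invariant form $\sum_{a,b}A(e_a,e_b)\langle e_a,dx\rangle\wedge i_{e_b}\vol_{S^{d-1}}$ on $\R^d\times S^{d-1}$. Its pullback under $u\mapsto(\nabla h(u),u)$ is $\langle A,D^2h\rangle\vol_{S^{d-1}}$. Integration of this form over the normal cycle yields a curvature measure $\Phi_A$ and an area measure $\Psi_A$, see \cite{SchuhmacherWannerer,KnoerrArea}. For smooth bodies with positive curvature, both have total mass $\int\langle A,D^2h_K\rangle\,du$. If $A\ge0$, both are non-negative on these bodies and hence on all bodies.

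The choice $A=\Id$ localizes a positive multiple $w$ of the mean width. Since the diameter is bounded by a multiple of $w$, we have $|\varphi|\le C\|\varphi\|w$. Thus $\varphi+C\|\varphi\|w$ defines a linear functional on the space $\{D^2h:h\in C^2(S^{d-1})\}$ that is non-negative on its positive semi-definite elements. This space contains $\Id$. By the extension theorem of M.~Riesz, the functional extends to a positive functional on all continuous fields, so it is given by a measure with values in the positive semi-definite forms. Averaging over $\SO(d)$ with a smooth probability density $\vartheta$, we obtain a smooth field $A\ge0$ such that $\Phi_A$ and $\Psi_A$ have total mass
\[
\vartheta*\varphi+C\|\varphi\|w\le2C\|\varphi\|w .
\]

Put $\varphi_0:=\varphi$. As $\SO(d)$ acts continuously on $\Val_1(\R^d)$, we can choose $\vartheta_j$ recursively such that $\varphi_{j+1}:=\varphi_j-\vartheta_j*\varphi_j$ satisfies $\|\varphi_{j+1}\|\le\|\varphi_j\|/2$. Then $\varphi=\sum_j\vartheta_j*\varphi_j$. Let $A_j$ be the field obtained from $\varphi_j$ and $\vartheta_j$. The measures $\Phi_{A_j}(K)$ and $\Psi_{A_j}(K)$ are non-negative and have mass at most $2^{1-j}C\|\varphi\|w(K)$. Their sums over $j$ therefore converge in total variation, uniformly on bounded sets of bodies, and define a curvature measure and an area measure. Their total mass is $\varphi$ plus a multiple of $w$, and we subtract the corresponding multiple of $\Phi_{\Id}$ or $\Psi_{\Id}$.
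\end{proof}

\subsection{Proof of Theorem \ref{thm:Weil}}
By Lemma \ref{lem:curvArea}, 1 implies 2. For $k=1$, statement 1 is Proposition \ref{prop:degreeOne}. For $k=d-1$, McMullen's theorem \cite{McMullen80} gives $\varphi(K)=\int g\,dS_{d-1}(K)$ with $g\in C(S^{d-1})$. If $\Theta_{d-1}$ denotes the support measure \cite[Chapter 4]{Schneider}, then $\Phi(K,\beta)=\int_{\beta\times S^{d-1}}g(u)\,d\Theta_{d-1}(K,(x,u))$ is a local extension. Thus 3 implies 1.

It remains to show that 2 fails for $2\le k\le d-2$. Let $n=d-1$, let $\mu$ be the valuation \eqref{eq:mu}, and suppose that the valuation $\varphi_\mu$ from \eqref{eq:phimu} is the total mass of an area measure $\Psi$. We may assume that $\Psi$ is $k$-homogeneous, and we denote its polarization by $\bar\Psi$. For convex functions $f_1,\dots,f_k$, choose bodies $K_i$ with $h_{K_i}(\cdot,-1)=f_i$ on $V$ and set
\[
\Psi'(f_1,\dots,f_k):=\bar\Psi(K_1,\dots,K_k)|_V .
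\]
By the locality of $\Psi$, this does not depend on the choice of the bodies. Hence $\Psi'$ extends to a multilinear map on differences of convex functions. It is local because $\Psi$ is also translation invariant. For $g_1,\dots,g_k\in C_c^\infty(V)$, the measure $\bar\Psi(\tilde g_1,\dots,\tilde g_k)$ is concentrated on $V$. The total mass of $\Psi'(g_1,\dots,g_k)$ is therefore
\[
\bar\varphi_\mu(\tilde g_1,\dots,\tilde g_k)=\bar\mu(g_1,\dots,g_k).
\]
This contradicts Proposition \ref{prop:nonlocal}.\qed

\subsection{Proof of Theorem \ref{thm:monotone}}
Let $\mathcal C$ be the set of monotone $\psi\in\Val_{d-k}(\R^d)$ with $\psi(B_1)\le1$. It is closed, bounded and convex. Let $\mathcal Y_N$ be the set of valuations \eqref{eq:mixed} with $\|\pi\|\le N$. It is closed, since these measures form a weak* compact set. Suppose that the theorem is false, so that $\mathcal C\subset\bigcup_N\mathcal Y_N$. By Baire's theorem, some $\mathcal C\cap\mathcal Y_N$ has an interior point $\psi_0$ relative to $\mathcal C$. Then there is $s>0$ with $\psi_0+s(\psi-\psi_0)\in\mathcal Y_N$ for all $\psi\in\mathcal C$. After enlarging $N$, we thus have $\mathcal C\subset\mathcal Y_N$.

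Let $n=d-1$ and $\Lambda>0$. Take $\mu$ and a test family with weight $H$ from Proposition \ref{prop:gap}. Let $F$ be given by Lemma \ref{lem:F}, and let $L:=K_F$ be the body from Section \ref{sec:prelimBodies}, which is contained in $B_C$. Define
\[
\psi(K):=V(K[d-k],L[k])+\sum_jV(K[d-k],\tilde g_{1j},\dots,\tilde g_{kj}).
\]
As in \cite{BernigFu}, we check monotonicity by means of the first variation. The Hessian of a $1$-homogeneous function annihilates the radial direction, so $|D^2\tilde g_{ij}|_{D^2h_L}=|D^2g_{ij}|_H$ at corresponding points of $U$. A symmetric matrix $A$ is a difference of two positive semi-definite matrices with sum $|A|_HH$, and mixed discriminants of positive semi-definite matrices are non-negative. Hence \eqref{eq:test} implies the inequality of mixed area measures
\[
\sum_j\big|S(K[d-k-1],\tilde g_{1j},\dots,\tilde g_{kj})\big|\le S(K[d-k-1],L[k])
\]
for every smooth body $K$ with positive curvature. If $K_0\subset K_1$ are two such bodies, the derivative of $\psi((1-s)K_0+sK_1)$ is therefore the integral of $h_{K_1}-h_{K_0}$ against a non-negative measure. By approximation, $\psi$ is monotone. The same inequality gives $\psi(B_1)\le2V(B_1[d-k],L[k])\le C$.

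Consequently $\psi$ has a representation \eqref{eq:mixed} with $\|\pi\|\le CN$. In other words,
\[
\varphi(L)+\sum_j\bar\varphi(\tilde g_{1j},\dots,\tilde g_{kj})=\int\bar\varphi(L_1,\dots,L_k)\,d\pi
\]
for all valuations $\varphi=V(K[d-k],\cdot\,[k])$. By polarization in $K$ and Alesker's theorem \cite{Alesker}, these span a dense subspace of $\Val_k(\R^d)$. Both sides are continuous in $\varphi$, so the identity holds for $\varphi_\mu$. Since $\|\varphi_\mu\|\le1$, we obtain $\Lambda\le C+CN$, which is false for large $\Lambda$.\qed

\section{Principal value integrals}\label{sec:PV}

Let $1\le k\le n$. We first show that every $\mu\in\VConv_k(\R^n)$ has a density in the sense of distributions that is a singular integral of integrable functions. The pairing of compactly supported distributions with smooth functions is written as an integral.

Let $\mathcal P$ be the space of $(k-1)$-homogeneous polynomials on symmetric matrices, and put $q_A(x):=\frac12\langle Ax,x\rangle$. For $g\in C_c^\infty(\R^n)$ define $R_\mu(g)\in\mathcal P$ by
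\[
R_\mu(g)(A):=\bar\mu(g,q_A,\dots,q_A).
\]

\begin{lemma}\label{lem:L1}
There are compactly supported $M_{ab}\in L^1(\R^n,\mathcal P)$ with $R_\mu=\sum_{a,b}\partial_a\partial_bM_{ab}$.
\end{lemma}
\begin{proof}
It suffices to consider the functional $\bar\mu(\cdot,q_A,\dots,q_A)$ for fixed $A\ge0$. Let $O$ be an open ball containing $\supp\mu$. If $g\in C^{1,1}(O)$, then $g+s|x|^2$ is convex and Lipschitz on $O$ for large $s$, so it extends to a convex function on $\R^n$ by infimal convolution with a cone. The functional is therefore defined on $C^{1,1}(O)$, and it depends only on $D^2g$. These Hessians form a weak* closed subspace of $L^\infty$.

If $D^2g_i\to D^2g$ weak*, then $g_i\to g$ uniformly after subtracting affine functions. We may use the same $s$ and the same cone for all $i$, so the convex extensions converge as well. Thus the functional is sequentially weak* continuous. Since $L^1$ is separable, the Krein--\v Smulian theorem shows that it is weak* continuous. By the Hahn--Banach theorem, it is given by an integrable matrix field on $O$.
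\end{proof}

\begin{proposition}\label{prop:CZ}
There are $P_0\in C_c^\infty(\R^n,\M_k)$, a compactly supported, vector-valued $L^1$-function $h$, and a matrix $T$ of Calder\'on--Zygmund convolution operators with compactly supported kernels such that the distribution $P=P_0+Th$ satisfies $\mu(f)=\int P_x(D^2f(x))\,dx$ for all smooth convex functions $f$.
\end{proposition}
\begin{proof}
Let $\mathsf D$ be the second order operator with constant coefficients that maps $\M_k$-valued to $\mathcal P$-valued distributions by
\[
(\mathsf DP)(g)(A)=\int\bar P_x(D^2g,A,\dots,A)\,dx .
\]
If $\mu$ is smooth with density $P$, then $R_\mu=\mathsf DP$. For a fixed element of $\M_k$, its derivative at $D^2f$ is a divergence free matrix field by the Piola identity. Integration by parts therefore gives
\[
\int P_x(D^2f)\,dx=\int f\cdot(\mathsf DP)_x(D^2f)\,dx
\]
for all compactly supported distributions $P$ and smooth $f$. In particular, $\mu(f)=\int f\cdot(R_\mu)_x(D^2f)\,dx$ for smooth valuations. By Theorem \ref{thm:PWS} and the relation $R_{\vartheta*\mu}=\vartheta*R_\mu$, this extends to all $\mu$. It is thus enough to solve $\mathsf DP=R_\mu$.

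The symbol $\mathsf D(\xi)$ is $\mathrm O(n)$-equivariant. With respect to invariant inner products, the non-zero eigenvalues of $\mathsf D(\xi)\mathsf D(\xi)^*$ are therefore $c_1|\xi|^4,\dots,c_r|\xi|^4$ with constants $c_i>0$. The product $\prod_i(\mathsf D(\xi)\mathsf D(\xi)^*-c_i|\xi|^4)$ vanishes on the range of $\mathsf D(\xi)$. Expanding it, we find a homogeneous operator $\mathsf E$ of order $4r-2$ with constant coefficients such that $\mathsf D\mathsf E\mathsf D=\Delta^{2r}\mathsf D$. Hence $\mathsf D\mathsf ER_\mu=\Delta^{2r}R_\mu$, first for smooth valuations and then by approximation for all $\mu$.

Let $\Gamma$ be the standard fundamental solution of $\Delta^{2r}$, multiplied by a cut-off function that equals $1$ near the origin. Then $\Delta^{2r}\Gamma=\delta_0-\vartheta$ with $\vartheta\in C_c^\infty(\R^n)$, so
\[
R_\mu=\vartheta*R_\mu+\mathsf D(\Gamma*\mathsf ER_\mu).
\]
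By Theorem \ref{thm:PWS}, $\vartheta*R_\mu=\mathsf DP_0$ for a smooth density $P_0$. By Lemma \ref{lem:L1}, the components of $\Gamma*\mathsf ER_\mu$ are finite sums of convolutions of compactly supported integrable functions with derivatives of $\Gamma$ of order $4r$. Up to a smooth function, each of these derivatives is the sum of a multiple of $\delta_0$ and a classical principal value kernel of degree $-n$.
\end{proof}

The passage from this distribution to truncated integrals goes back to Titchmarsh \cite{Titchmarsh}, who treated the conjugate function. We include the short argument.

\begin{proof}[Proof of Theorem \ref{thm:PV}]
Let $P$ now be the function $P_0+Th$, where the singular integral is taken pointwise almost everywhere. It has compact support. Let $h=g+b$ be the Calder\'on--Zygmund decomposition at height $s$, let $\Omega$ be the union of its cubes, and let $\Omega^*$ be the union of the enlarged cubes, see \cite[Chapter II]{Stein}. For $s\to\infty$ we have $\int_\Omega|h|\to0$, and therefore
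\[
s\vol(\Omega^*)\to0,\qquad\|b\|_{L^1}\to0,\qquad\int_{\R^n\setminus\Omega^*}|Tb|\to0 .
\]
Moreover,
\[
\|Tg\|_{L^2}^2\le C\int|h|\min(|h|,s)+Cs\int_\Omega|h|=o(s).
\]
Chebyshev's inequality now gives $\vol\{|P|>s\}=o(1/s)$. Thus $G:=\Omega^*\cup\{|P|>s\}$ has measure $o(1/s)$. The integrals over $G$ of $1_{\{|P|\le s\}}|P|$, $|P_0|$ and $|Tg|$ all tend to $0$, the last one by the Cauchy--Schwarz inequality. Outside $G$ we have $1_{\{|P|\le s\}}P-P_0-Tg=Tb$. It follows that
\[
\|1_{\{|P|\le s\}}P-P_0-Tg\|_{L^1}\to0 .
\]
Since $g\to h$ in $L^1$, the functions $1_{\{|P|\le s\}}P$ converge to the distribution in Proposition \ref{prop:CZ}. Their supports lie in a fixed compact set, so the theorem follows.
\end{proof}

\end{document}
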